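\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\rH}{\mathrm H}
\newcommand{\Gexp}{\Gamma^{\exp}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ev}{ev}

\title[Entropy and periodic orbits on almost every energy level]{Cotangent bundles, Entropy and Periodic orbits on almost every energy level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The topology of a closed manifold $Q$ can force every geodesic flow on it to have positive entropy, or to have infinitely many periodic orbits. Does it force the same for a Hamiltonian on $T^*Q$ that satisfies no convexity, contact type or genericity condition?

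We show that it does, on almost every energy level enclosing the zero section. Almost every such level has positive topological entropy if $Q$ is rationally hyperbolic or $\pi_1(Q)$ grows exponentially. Almost every such level has infinitely many periodic orbits if $Q$ is simply connected and its rational cohomology ring needs at least two generators. The entropy statement follows from a sharp integral inequality for the times of the trajectories that join two cotangent fibers.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $Q$ be a closed connected manifold of dimension $n \geq 1$. Throughout, $H : T^*Q \to \R$ is a $C^\infty$ function which is proper and bounded below, and $c_H$ is its maximum on the zero section. Each level $H^{-1}(c)$ is compact and invariant under the Hamiltonian flow, and it encloses the zero section when $c > c_H$.

If $H$ is the kinetic energy of a Riemannian metric, then the loop spaces of $Q$ govern this flow. They produce many geodesics between two points \cite{Ser,Gro}, positive topological entropy \cite{Din,Man,Yom,Pat} and infinitely many closed geodesics \cite{GM,VS}. For a general $H$, the {\it almost existence} theorems that began with \cite{HZ,HV,Str} provide a periodic orbit on almost every level. This leaves two questions. Does the topology of $Q$ force infinitely many periodic orbits on almost every level? Does it force positive entropy there? We answer both for levels that enclose the zero section.

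\begin{theorem} \label{theorem:show}
The following statements hold for almost every $c > c_H$.
\begin{enumerate}
\item If $\pi_1(Q)$ has exponential growth, or if $Q$ is simply connected and $\dim (\pi_*(Q) \otimes \Q) = \infty$, then the flow on $H^{-1}(c)$ has positive topological entropy.
\item If $Q$ is simply connected and the ring $\rH^*(Q;\Q)$ is not generated by one element, then $H^{-1}(c)$ carries infinitely many geometrically distinct periodic orbits.
\item For almost every $(q,q') \in Q \times Q$ there are infinitely many trajectories in $H^{-1}(c)$ from $T^*_qQ$ to $T^*_{q'}Q$.
\end{enumerate}
\end{theorem}

These are consequences of a more precise result, for which we need some notation. Homology has $\Z/2$ coefficients unless we say otherwise. Fix a Riemannian metric on $Q$ and let $D_r \subset T^*Q$ be the set of covectors of length at most $r$.

Let $q \neq q'$ be points of $Q$. A {\it chord} of {\it energy} $c$ and {\it time} $t>0$ is a flowline $\gamma : [0,t] \to H^{-1}(c)$ from $T_q^*Q$ to $T_{q'}^*Q$. Let $N_c(T)$ be the number of chords of energy $c$ and time at most $T$. Let $g(\ell)$ be the dimension of the subspace of the homology of the space of paths from $q$ to $q'$ that is carried by paths of length at most $\ell$. Put
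\[ T_j(c) := \inf\{T : N_c(T) \geq j\} \in [0,\infty], \qquad \ell_j := \inf\{\ell : g(\ell) \geq j\}. \]
So $T_j(c)$ is the time of the $j$th quickest chord of energy $c$. Every $\ell_j$ is finite, because the path space has infinite dimensional homology \cite{Ser}.

\begin{maintheorem} \label{theorem:main}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item For every $q \in Q$ and almost every $q' \in Q$ the following holds. If $a<b$ and $0 \leq r \leq R$ satisfy
\begin{equation} \label{eqn:nested}
D_r \subset \{H \leq a\}, \qquad \{H \leq b\} \subset D_R,
\end{equation}
then for every $k \geq 1$,
\begin{equation} \label{eqn:main}
\int_a^b \big(T_1(c) + \cdots + T_k(c)\big)\, dc \ \leq \ (R-r)(\ell_1 + \cdots + \ell_k).
\end{equation}
\item Suppose that $Q$ is simply connected and that the $\Z/2$ Betti numbers of its free loop space are unbounded. Then $H^{-1}(c)$ carries infinitely many geometrically distinct periodic orbits for almost every $c>c_H$.
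\end{enumerate}
\end{maintheorem}

The proof is outlined in Section \ref{section:sketch}. Write $h(c)$ for the topological entropy of the flow on $H^{-1}(c)$, and define the growth rates
\[ \Gamma(Q) := \limsup_{\ell \to \infty} \frac{\log g(\ell)}{\log \ell}, \qquad \Gexp(Q) := \limsup_{\ell \to \infty} \frac{\log g(\ell)}{\ell}. \]
Neither depends on $q$ or $q'$. The second depends on the metric and is at least its volume entropy.

\begin{corollary} \label{corollary:main}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item If $\Gexp(Q)>0$ and (\ref{eqn:nested}) holds, then
\begin{equation} \label{eqn:entropy}
\int_a^b \frac{dc}{h(c)} \ \leq \ \frac{R-r}{\Gexp(Q)},
\end{equation}
where $1/0 := \infty$.
\item For every $q$ and almost every $(q',c)$ with $c>c_H$,
\[ \limsup_{T \to \infty} \frac{\log N_c(T)}{\log T} \geq \Gamma(Q). \]
\end{enumerate}
\end{corollary}

Some examples show what can be expected of such statements.
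\begin{enumerate}
\item If the metric has non-positive curvature, $H = \frac12 |p|^2$, $a = r^2/2$ and $b = R^2/2$, then (\ref{eqn:main}) is an equality for every $k$. By \cite{Man}, so is (\ref{eqn:entropy}). Thus (\ref{eqn:entropy}) is a sharp extension of Manning's inequality to arbitrary Hamiltonians.
\item Exceptional levels occur. The zero level of $(|p|^2-1)^3$ consists of fixed points.
\item The restriction $c>c_H$ cannot be dropped. Near its minimum $H$ can be a non-resonant harmonic oscillator, whose levels have zero entropy and exactly $n$ periodic orbits.
\item The topological hypothesis in Theorem \ref{theorem:show} (2) cannot be dropped. Katok's Finsler metrics on rank one symmetric spaces have finitely many closed geodesics \cite{Zil}.
\end{enumerate}

We give two further applications. A closed hypersurface $\Sigma$ is {\it stable} if it has a tubular neighborhood $\Sigma \times (-\epsilon,\epsilon)$ in which the characteristic foliation of $\Sigma \times \{s\}$ is independent of $s$. Hypersurfaces of contact type are stable.

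\begin{corollary} \label{corollary:stable}
Parts (1) and (2) of Theorem \ref{theorem:show} hold for every stable hypersurface in $T^*Q$ that bounds a compact neighborhood of the zero section.
\end{corollary}

\begin{corollary} \label{corollary:robust}
Let $W$ be a closed symplectic manifold of dimension at least $4$ and let $E>0$. The functions in $C^\infty(W)$ whose Hamiltonian flow has topological entropy at least $E$ contain a set which is open and dense in the $C^0$ topology.
\end{corollary}

We now compare these results with earlier work. For fiberwise starshaped levels, where the flow is a Reeb flow, positivity of entropy is due to Macarini and Schlenk \cite{MS}, who built on \cite{FS}. It was extended to boundaries of other Liouville domains in \cite{AM1} and to positive contactomorphisms in \cite{Dah}, and sharp constants appear in \cite{AASS}. Positive entropy after a perturbation of a Tonelli system is studied in \cite{CMP}. The Gromoll--Meyer theorem for Reeb flows is due to McLean \cite{McL12} and to Hryniewicz and Macarini \cite{HM}. These results use a contact or convexity condition. Stability of entropy in the sense of Corollary \ref{corollary:robust} is known for surface maps and three dimensional Reeb flows \cite{AM2,ADMP}, by methods special to those dimensions.

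Without such conditions, Hofer and Viterbo \cite{HV} found a periodic orbit near any hypersurface enclosing the zero section. Refinements give an orbit on almost every level, or in a prescribed free homotopy class \cite{BPS,Web,BK}. The latter yields many orbits when $\pi_1(Q)$ is large, but not when $Q$ is simply connected. There are analogous results for a single chord \cite{LR,EP}, and the case $k=1$ of (\ref{eqn:main}) is close to the time estimates of Entov and Polterovich \cite{EP}. Multiplicity on almost every level is known for exact magnetic flows on surfaces \cite{AMMP}. Prasad \cite{Pra} notes that for general Hamiltonians such quantitative forms of almost existence had been open since the late 1980s. In $\R^4$ he obtains two orbits on almost every compact regular level, and infinitely many for generic $H$. As far as we know, Theorem \ref{theorem:show} is the first result that gives positive entropy or infinitely many periodic orbits on almost every level of an arbitrary Hamiltonian over a simply connected base. We prove nothing about the multiplicity problem in $\R^{2n}$.

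The main idea comes from McLean's work on affine varieties and links of singularities \cite[Section 4]{McL}. He composes a Hamiltonian, whose levels need not have contact type, with a step function. He then traps the result between two radial Hamiltonians and discards the orbits at infinity by an action cutoff. This bounds the growth rate of wrapped Floer cohomology by a count of chords. (Related constructions occur in \cite{Vit,BPS,MS}.) His bound needs transversality and counting hypotheses that hold for all times on a fixed interval of energies, which he gets from a normal crossing divisor. We use the bound in the other direction, and we remove those hypotheses by sliding the step and differentiating. The device of differentiating a monotone minimax value with respect to the energy is Struwe's \cite{Str}.

\section{Basic Definitions and Properties}

\subsection{Filtered Floer Homology}

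Let $\pi : T^*Q \to Q$ be the projection, $\lambda = p\,dq$ and $\omega = d\lambda$. The vector field of a Hamiltonian $K : \R/\Z \times T^*Q \to \R$ is given by $\iota_{X_K}\omega = -dK$, and $\phi^t_K$ is its flow. We treat two cases together.

{\it Open case}: Points $q \neq q'$ are fixed. An {\bf orbit} of $K$ is a flowline $x : [0,1] \to T^*Q$ from $T_q^*Q$ to $T_{q'}^*Q$. We let $\cP$ be the space of paths in $Q$ from $q$ to $q'$. All homology groups are summed over all degrees.

{\it Closed case}: $Q$ is simply connected and an integer $d>n$ is fixed. An {\bf orbit} of $K$ is a flowline $x : [0,1] \to T^*Q$ with $x(0)=x(1)$. We let $\cP$ be the free loop space of $Q$. A homology group written without a subscript means its degree $d$ part. Floer homology is graded by the Conley--Zehnder index, normalized so that \ref{item:loops} below preserves degrees.

In both cases $\cP^{\leq \ell} \subset \cP$ consists of the paths of length at most $\ell$. For each integer $1 \leq j \leq \dim \rH(\cP)$, let $\ell_j$ be the infimum of those $\ell$ for which $\rH(\cP^{\leq \ell}) \to \rH(\cP)$ has rank at least $j$. We have $\ell_1>0$. In the open case this is because $q \neq q'$. In the closed case it is because short loops retract onto $Q$ and $d>n$. The lengths of the geodesics in $\cP$ form a closed set $\mathcal S$ of measure zero.

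\begin{defn}
A Hamiltonian $K$ is {\bf admissible} if outside a compact set it equals $\mu |p| + C$, for a constant $C$ and a positive {\bf slope} $\mu \notin \mathcal S$. The {\bf action} of an orbit $x$ is
\[ \mathcal A_K(x) := \int_0^1 x^*\lambda - \int_0^1 K(t,x(t))\,dt, \]
and $\Spec(K)$ is the set of all actions of orbits. An {\bf isolated set} of orbits is a compact connected set of orbits, all of the same action, which is open in the set of all orbits.
\end{defn}

For admissible $K$ the set $\Spec(K)$ is compact and has measure zero. Orbits are critical points of the action. Hence a smooth family of orbits $x_s$ of a smooth family of Hamiltonians $K_s$ satisfies
\begin{equation} \label{eqn:variation}
\frac{d}{ds} \mathcal A_{K_s}(x_s) = -\int_0^1 (\partial_s K_s)(t,x_s(t))\,dt.
\end{equation}

Let $K$ be admissible and let $-\infty \leq \alpha<\beta \leq \infty$ lie outside $\Spec(K)$. The Floer homology $HF^{(\alpha,\beta)}(K)$ is the homology of a complex generated by the orbits, with action in $(\alpha,\beta)$, of a small non-degenerate perturbation of $K$. The differential lowers the action. An isolated set $Z$ has a local Floer homology $HF^{\rm loc}(K,Z)$, which depends only on $K$ and $\omega$ near $Z$. See \cite{Vit,BPS,AS,AbS} for the first construction and \cite[Section 2]{McL12} for the second.

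\subsection{Properties of Floer Homology} \label{section:properties}

For a compact set $M \subset T^*Q$, let $\cH(M)$ be the set of admissible $K$ with $K<0$ on $\R/\Z \times M$ and $-1 \notin \Spec(K)$. It is directed by $\leq$. We use Floer theory only through the following known facts. The ends of an action window are always assumed to lie outside the relevant spectra.

\begin{enumerate}[label=(HF\arabic*)]
\item \label{item:action}
For $\alpha<\beta<\beta'$ there are natural {\bf action maps} forming an exact sequence
\[ HF^{(\alpha,\beta)}(K) \to HF^{(\alpha,\beta')}(K) \to HF^{(\beta,\beta')}(K). \]

\item \label{item:continuation}
For $K \leq K'$ there are {\bf continuation maps} $HF^{(\alpha,\beta)}(K) \to HF^{(\alpha,\beta)}(K')$. They are compatible with composition and with the action maps.

\item \label{item:local}
Suppose that the orbits with action in $(\alpha,\beta)$ all have the same action and form finitely many isolated sets $Z_i$ (possibly none). Then
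\[ \dim HF^{(\alpha,\beta)}(K) \leq \sum_i \dim HF^{\rm loc}(K,Z_i). \]
A non-degenerate orbit contributes at most $1$ to this sum.

\item \label{item:loops}
For $R>0$ and $\beta \in (-1,\infty]$ with $\beta/R \notin \mathcal S \cup \{0\}$ there are isomorphisms
\[ \varinjlim_{K \in \cH(D_R)} HF^{(-1,\beta)}(K) \cong \rH(\cP^{\leq \beta/R}) \]
under which the action maps become the maps induced by inclusion.

\item \label{item:transfer}
For $0<r \leq R$ the natural map
\[ \varinjlim_{K \in \cH(D_R)} HF^{(-1,\infty)}(K) \to \varinjlim_{K \in \cH(D_r)} HF^{(-1,\infty)}(K) \]
is an isomorphism.

\item \label{item:iteration}
(Closed case.) Suppose that an open subset of $T^*Q$ is symplectomorphic to $((1-\epsilon,1+\epsilon) \times U, d(\varrho\vartheta))$. Here $\varrho$ is the first coordinate and $\vartheta$ is a contact form on $U$ with exactly one simple closed Reeb orbit $y$, of period $t_y$. Then there are constants $C_y$ and $\Delta_y$ with the following property. Let $m \geq 1$ and let $K = f(\varrho)$ near $\{\varrho_0\} \times y$, where $f'(\varrho_0) = m t_y$ and $f''(\varrho_0)>0$. Then the circle $Z$ of orbits of $K$ lying on $\{\varrho_0\} \times y$ is an isolated set, $\dim HF_d^{\rm loc}(K,Z) \leq C_y$ for all $d$, and $HF_d^{\rm loc}(K,Z)=0$ if $|d - m\Delta_y|>C_y$.
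\end{enumerate}

Property \ref{item:loops} is the filtered form of the isomorphism between the Floer homology of $T^*Q$ and the homology of $\cP$; see \cite{AS,Web,CHO}. For \ref{item:transfer}, note that convex functions of $|p|$ are cofinal in both directed sets. All of their orbits have positive action, so the cutoff at $-1$ has no effect, and unfiltered Floer homology depends only on the slope. Property \ref{item:iteration} is proved in \cite[Section 3]{McL12} from the iteration theorem of Ginzburg and G\"urel \cite{GG}. It is needed only for part (b) of the Main Theorem.

\subsection{Spectral Numbers of Compact Sets} \label{section:spectral}

Fix $r>0$ and put
\[ V := \varinjlim_{K \in \cH(D_r)} HF^{(-1,\infty)}(K) \cong \rH(\cP). \]
From now on the indices $j$ and $k$ are integers between $1$ and $\dim V$.

\begin{defn}
For $K \in \cH(D_r)$ and $\beta \in (-1,\infty) \setminus \Spec(K)$, let $\rho_K(\beta)$ be the rank of $HF^{(-1,\beta)}(K) \to V$. This is non-decreasing in $\beta$. The {\bf spectral numbers} of $K$, and of a compact set $M \supset D_r$, are
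\[ \sigma_j(K) := \inf\{\beta : \rho_K(\beta) \geq j\}, \qquad \sigma_j(M) := \inf_{K \in \cH(M)} \sigma_j(K), \]
where $\inf \emptyset = \infty$.
\end{defn}

\begin{lemma} \label{lemma:spectral}
\leavevmode
\begin{enumerate}
\item If $K \leq K'$ then $\sigma_j(K') \leq \sigma_j(K)$.
\item If $D_r \subset M \subset M' \subset D_R$ then
$r\ell_j \leq \sigma_j(M) \leq \sigma_j(M') \leq R\ell_j$.
\item Let $A>-1$. Suppose that the orbits of $K$ with action near $A$ all have action $A$ and form finitely many isolated sets $Z_i$. Then the number of $j$ with $\sigma_j(K)=A$ is at most $\sum_i \dim HF^{\rm loc}(K,Z_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \ref{item:continuation}, the map $HF^{(-1,\beta)}(K) \to V$ factors through $HF^{(-1,\beta)}(K')$ for a dense set of $\beta$. This gives (1).

Since $\cH(M') \subset \cH(M)$, the number $\sigma_j(M)$ is monotone in $M$. By \ref{item:loops} and \ref{item:transfer}, for a dense set of $\beta$ the supremum of $\rho_K(\beta)$ over $K \in \cH(D_R)$ is the rank of $\rH(\cP^{\leq \beta/R}) \to \rH(\cP)$. So $\sigma_j(D_R) = R\ell_j$ for every $R \geq r$, and (2) follows.

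For (3), choose $\beta<A<\beta'$ close to $A$. The number of $j$ with $\sigma_j(K)=A$ is at most $\rho_K(\beta') - \rho_K(\beta)$. This is at most the dimension of the cokernel of $HF^{(-1,\beta)}(K) \to HF^{(-1,\beta')}(K)$. Now apply \ref{item:action} and \ref{item:local}.
\end{proof}

\subsection{Proofs of Theorem \ref{theorem:show} and of the Corollaries}

In this subsection we assume the Main Theorem. The functions that we integrate are Borel. Indeed, for fixed $T$ and $j$ the set of $(q,q',c)$ with $N_c(T) \geq j$ is $\sigma$-compact. Also, the largest size of a subset of $H^{-1}(c)$ whose points separate to distance at least $\epsilon$ within time $T$ is upper semicontinuous in $c$, so $h$ is Borel.

\begin{proof}[Proof of Corollary \ref{corollary:main}]
(a) We first bound the number of chords by the entropy, in the usual way (compare \cite{Pat,MS}). Fix $q$. Almost every $c$ is a regular value of both $H$ and $H|_{T_q^*Q}$. For such $c$, the set $\Lambda_c := H^{-1}(c) \cap T_q^*Q$ is a closed submanifold of dimension $n-1$ of the closed manifold $H^{-1}(c)$. The area formula for the map $(0,T] \times \Lambda_c \to Q$, $(t,p) \mapsto \pi(\phi_H^t(p))$, gives
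\[ \int_Q N_c(T)\, dq' \leq C \int_0^T \vol(\phi_H^t(\Lambda_c))\,dt \]
with $C$ independent of $T$. Yomdin's theorem \cite{Yom} states that, for a $C^\infty$ flow on a closed manifold, the exponential growth rate of the volume of a compact smooth submanifold is at most the topological entropy. Hence $\sum_{T \in \N} e^{-h'T} N_c(T)$ is integrable in $q'$ for each $h'>h(c)$.

By Fubini's theorem we can therefore fix a point $q'$ for which Main Theorem \ref{theorem:main} (a) holds and such that, for almost every $c$, we have $N_c(T) = O(e^{h'T})$ for all $h'>h(c)$. For these $c$ we get $T_j(c) \geq (\log j)/h' - O(1)$, and so
\[ \liminf_{k \to \infty} \frac{T_1(c)+\cdots+T_k(c)}{k \log k} \geq \frac{1}{h(c)}. \]
Choose $L_i \to \infty$ with $(\log g(L_i))/L_i \to \Gexp(Q)$ and put $k_i := g(L_i)$. Then $k_i \to \infty$ and $\ell_1+\cdots+\ell_{k_i} \leq k_iL_i$. Divide (\ref{eqn:main}) for $k=k_i$ by $k_i \log k_i$. Fatou's lemma gives (\ref{eqn:entropy}).

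(b) Let $b>c_H$ and choose $R$ so that (\ref{eqn:nested}) holds with $a=c_H$ and $r=0$. Inequality (\ref{eqn:main}) with $2k$ in place of $k$ gives $\int_a^b T_k(c)\,dc \leq 2R\,\ell_{2k}$. Choose $L_i \to \infty$ with $\log g(L_i)/\log L_i \to \Gamma(Q)$ and put $k_i := \lfloor g(L_i)/2 \rfloor$. By Fatou's lemma, $\liminf_i T_{k_i}(c)/L_i$ is finite for almost every $c \in [a,b]$. For each such $c$ there is a constant $C$ with $N_c(CL_i) \geq k_i$ for infinitely many $i$, which proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:show}]
For each $b>c_H$, condition (\ref{eqn:nested}) holds with $a=c_H$, $r=0$ and some $R$. So (\ref{eqn:main}) shows that every $T_k$ is finite almost everywhere, and (3) follows from Fubini's theorem.

For (1) it is enough, by (\ref{eqn:entropy}), to check that $\Gexp(Q)>0$. If $\pi_1(Q)$ grows exponentially, this follows by counting components of the path space. In the other case the sums $\sum_{i \leq m} \dim \rH_i(\Omega Q;\Q)$ grow exponentially in $m$ \cite[Section 33]{FHT}. The $\Z/2$ Betti numbers are at least as large. By Gromov's theorem \cite{Gro}, all homology classes of degree at most $m$ are carried by paths of length $O(m)$. So again $\Gexp(Q)>0$.

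Under the hypothesis of (2), the rational Betti numbers of the free loop space are unbounded \cite{VS}. Its integral homology groups are finitely generated, so its $\Z/2$ Betti numbers are unbounded too, and Main Theorem \ref{theorem:main} (b) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:stable}]
Choose $H$ to be negative inside $\Sigma$, positive outside $\Sigma$, and equal near $\Sigma$ to the coordinate $s$ of the tubular neighborhood, oriented outwards. Then $c_H<0$. For small $|c|$, the flow on $H^{-1}(c)$ is conjugate to a smooth time change of the flow on $\Sigma$. Such a time change preserves both positivity of entropy and the number of periodic orbits.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:robust}]
Let $\dim W = 2n$. The closed non-orientable surface of Euler characteristic $-4$ has a Lagrangian embedding in $\C^2$ \cite{Giv}. Its product with $n-2$ circles is a Lagrangian $Q \subset \C^n$ whose fundamental group grows exponentially. Fix a metric on $Q$.

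Let $F_0 \in C^\infty(W)$ and $\epsilon>0$. Choose a closed Darboux ball $B \subset W$ on which $F_0$ varies by less than $\epsilon$. A rescaled copy of $Q$ lies in the interior of $B$. By Weinstein's neighborhood theorem, $D_R$ embeds symplectically in $B$ for all small $R$. Take $R \leq \epsilon\, \Gexp(Q)/E$. Let $\psi : W \to [0,1]$ be a smooth function equal to $1$ on $Q$ and supported in the interior of $D_R$. Put $F_1 := F_0 - 4\epsilon\psi$, $a := \max_B F_0 - 3\epsilon$ and $b := a+\epsilon$.

Every smooth $F$ with $|F-F_1|<\epsilon$ satisfies $F<a$ on $Q$ and $F>b$ on $\partial D_R$. So $F|_{D_R}$ extends to a proper function $H$ on $T^*Q$ which exceeds $b$ outside $D_R$. For $c \leq b$ the level $H^{-1}(c)$ is a compact invariant set of the flow of $F$. By (\ref{eqn:entropy}) with $r=0$, this flow has entropy at least $\epsilon\,\Gexp(Q)/R \geq E$. Since $|F_1 - F_0| \leq 4\epsilon$, the corollary follows.
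\end{proof}

\section{Sketch of the Proof of Main Theorem \ref{theorem:main}} \label{section:sketch}

Write $M_c := \{H \leq c\}$. We compare an upper and a lower bound for the rate at which the numbers $\sigma_j(M_c)$ increase with $c$.

{\bf Step 1}: By Lemma \ref{lemma:spectral}, the function $c \mapsto \sigma_j(M_c)$ on $[a,b]$ is monotone and takes values in $[r\ell_j,R\ell_j]$. So it has a finite derivative almost everywhere, and the integral of this derivative is at most $(R-r)\ell_j$.

{\bf Step 2}: We approximate $\sigma_j(M_s)$ by the spectral numbers of $f(H-s)$, where $f$ is a steep and very high step. An orbit of $f(H-s)$ on the step is a trajectory of $H$ whose time is the slope of $f$ there. As $H$ has no contact type property, the action of such an orbit does not bound its time. However, by (\ref{eqn:variation}) the {\it derivative} of the action with respect to $s$ is equal to the time.

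A trajectory of short time appears twice, at the foot and at the top of the step. The copy at the top has very negative action and is removed by the cutoff at $-1$. So if few trajectories have time less than $T$, then few spectral numbers can move at speed less than $T$. We need no information about the remaining trajectories, because a small perturbation makes them non-degenerate and keeps their speeds above $T$. This is carried out in Section \ref{section:bounds}.

{\bf Step 3}: We describe the trajectories of time at most $T$ near one level, on an interval of energies which is allowed to shrink as $T$ grows. For chords, Sard's theorem makes this possible at almost every level. For a level with finitely many periodic orbits, we change the neighboring levels so that near those orbits they are copies of the given one. This is possible because every hypersurface has contact type near a single periodic orbit. Section \ref{section:controlled} contains both arguments.

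In Section \ref{section:proof} we combine the steps. For chords they give
\[ T_1(c)+\cdots+T_k(c) \leq \frac{d}{dc} \big(\sigma_1(M_c)+\cdots+\sigma_k(M_c)\big) \]
almost everywhere, and we integrate. At a level with finitely many periodic orbits they show that some spectral number has no finite derivative.

\section{Lower Bounds for the Increase of Spectral Numbers} \label{section:bounds}

In the open case, a {\bf trajectory} of $H$ means a chord. In the closed case, a trajectory of time $t>0$ is a flowline $\R/t\Z \to T^*Q$, taken up to a shift of time. The period $t$ need not be minimal.

\begin{defn} \label{defn:controlled}
Let $c_0<c_1$ and $T>0$. We say that $H$ is {\bf $T$-controlled} on $[c_0,c_1]$, with {\bf weights} $m_1,\dots,m_N \in \Z_{\geq 0}$, if the following holds for some $T'>T$.
\begin{enumerate}[label=(C\arabic*)]
\item \label{item:families}
For each $c \in [c_0,c_1]$ there are exactly $N$ trajectories $\gamma_1(c),\dots,\gamma_N(c)$ of energy $c$ and time at most $T'$. They depend smoothly on $c$, and their times $t_i(c)$ lie in $(0,T)$.
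\item \label{item:weights}
Let $c \in (c_0,c_1)$ and let $f$ be a smooth function with $f'(c)=t_i(c)$ and $f''(c)>|t_i'(c)|$. Then the orbits of $f \circ H$ obtained by reparameterizing $\gamma_i(c)$ form an isolated set whose local Floer homology has dimension at most $m_i$.
\end{enumerate}
We allow $N=0$. The {\bf speed sequence} $\tau_1 \leq \tau_2 \leq \cdots$ lists each of the numbers $\min_c t_i(c)$ exactly $m_i$ times, followed by infinitely many copies of $T$.
\end{defn}

This section is devoted to the following estimate.

\begin{theorem} \label{theorem:speed}
Suppose that $H$ is $T$-controlled on $[c_0,c_1]$ and that $D_r \subset M_{c_0}$. Then for each $k$,
\[ \sum_{j=1}^k \big(\sigma_j(M_{c_1}) - \sigma_j(M_{c_0})\big) \geq (c_1-c_0)(\tau_1+\cdots+\tau_k). \]
\end{theorem}

Most of the work lies in building a suitable family of Hamiltonians.

\begin{lemma} \label{lemma:family}
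Assume the hypotheses of Theorem \ref{theorem:speed}. Let $K^+ \in \cH(M_{c_1})$, $0<\delta<c_1-c_0$ and $J := [c_0,c_1-\delta]$. There are a smooth family of admissible Hamiltonians $(K_s)_{s \in J}$ and an open subset $J'$ of full measure in the interior of $J$ with these properties.
\begin{enumerate}
\item $K_s \geq K^+$ and $\partial_s K_s \leq 0$ everywhere, and $K_s<0$ on $M_{c_0}$.
\item $-1 \notin \Spec(K_s)$ for $s \in J'$.
\item For $s$ near any given point of $J'$ there are disjoint isolated sets $Z_1(s),\dots,Z_P(s)$ of orbits of $K_s$, where $P \geq N$, whose actions $A_i(s)$ are smooth in $s$ and such that:
\begin{itemize}
\item for $i \leq N$ we have $\dim HF^{\rm loc}(K_s,Z_i(s)) \leq m_i$ and $A_i'(s) \geq \min_c t_i(c)$;
\item for $i>N$ the set $Z_i(s)$ is one non-degenerate orbit and $A_i'(s) \geq T$;
\item every other orbit of $K_s$ has action at most $r\ell_1/2$.
\end{itemize}
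\end{enumerate}
\end{lemma}

\begin{proof}
{\it Step 1: An autonomous family.}
Choose $\nu \in (0,r\ell_1/2)$ with $K^+<-\nu$ on $M_{c_1}$. Choose an admissible function $G \geq 0$ of $|p|$ which vanishes near $M_{c_1}$ and has the same slope as $K^+$. Let $B_0$ be so large that
\begin{equation} \label{eqn:height}
B_0+G \geq K^+, \qquad \Spec(G) \subset (-\infty,B_0-2), \qquad \int_{\gamma_i(c)} \lambda + T'\delta < B_0-2
\end{equation}
for all $i$ and all $c \in [c_0,c_1]$. Choose a smooth function $f : \R \to \R$ as follows.
\begin{enumerate}[label=(f\arabic*)]
\item $f=-\nu$ on $(-\infty,0]$, and $f$ is equal to a constant $B \geq B_0$ on $[\delta,\infty)$.
\item \label{item:unimodal}
For some $\delta_1 \in (0,\delta)$ we have $f''>0$ on $(0,\delta_1)$, $f''<0$ on $(\delta_1,\delta)$ and $f'(\delta_1)>T'$.
\item \label{item:steep}
$f''>\max_{i,c}|t_i'(c)|$ at all points of $(0,\delta_1)$ where $\min_{i,c} t_i(c) \leq f' \leq T$.
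\end{enumerate}
To do so, let $f'$ be a bump on $[0,\delta]$ which rises steeply to the value $T'$ and then continues to a high enough peak. For $s \in J$ put
\[ K_s^0 := f(H-s)+G. \]
This is admissible, equals $-\nu$ on $M_{c_0}$ and is non-increasing in $s$. On $M_{c_1}$ we have $K_s^0 \geq -\nu>K^+$. Outside $M_{c_1}$ we have $K_s^0 = B+G \geq K^+$.

{\it Step 2: Its orbits.}
The sets $\{H \leq s\}$, $\{s<H<s+\delta\}$ and $\{H \geq s+\delta\}$ are invariant under the flow of $K_s^0$. Orbits in the first set are constant and have action $\nu$. Orbits in the third are orbits of $B+G$, so their action is less than $-2$ by (\ref{eqn:height}). An orbit in the second set is a reparameterized trajectory $\gamma$ of $H$, of some energy $c$ and of time $f'(c-s)$. Its action is $\int_\gamma \lambda - f(c-s)$. By \ref{item:families} there are three possibilities.

(i) $\gamma=\gamma_i(c)$ and $c-s>\delta_1$. Then $f' \leq T'$ on $[c-s,\delta]$ by \ref{item:unimodal}, so $f(c-s) \geq B-T'\delta$. The action is less than $-2$ by (\ref{eqn:height}).

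(ii) $\gamma=\gamma_i(c)$ and $c-s<\delta_1$. Then $c$ is a zero of the function $c \mapsto f'(c-s)-t_i(c)$ on $[s,s+\delta_1]$. This function is negative at $s$ and positive at $s+\delta_1$. By \ref{item:steep} its derivative is positive at every zero. So for each $i$ it has exactly one zero $e_i(s)$, which is smooth in $s$. Let $Z_i(s)$ be the corresponding set of orbits. By \ref{item:weights} it is isolated and its local Floer homology has dimension at most $m_i$. By (\ref{eqn:variation}) its action satisfies
\[ A_i'(s) = f'(e_i(s)-s) = t_i(e_i(s)). \]

(iii) $f'(c-s)>T'$. We call such orbits {\it long}.

{\it Step 3: Perturbing the long orbits.}
Choose a smooth function $\chi : \R \to [0,1]$ which has compact support in $\{f'>T\}$ and equals $1$ near $\{f' \geq T'\}$. Given smooth compactly supported functions $v_1,\dots,v_L$ on $(0,1) \times T^*Q$ and a vector $w \in \R^L$, put $v_w := \sum_l w_lv_l$ and
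\[ K_s^w := K_s^0 + \chi(H-s)\,v_w. \]
Then
\begin{equation} \label{eqn:sderivative}
-\partial_s K_s^w = f'(H-s) + \chi'(H-s)\,v_w.
\end{equation}
For small $w$ this is non-negative, because $f'>T$ on the support of $\chi$. The perturbation is supported in the compact set $Y_s := \{H-s \in \operatorname{supp}\chi\}$, which lies in $M_{c_1} \setminus M_{c_0}$. So property (1) holds for $K_s^w$ when $w$ is small.

The complement of $Y_s$ is invariant under the flow of $K_s^0$, and $K_s^w=K_s^0$ there. Hence the orbits of $K_s^w$ are the orbits of $K_s^0$ that are not long, together with some orbits contained in $Y_s$. We call the latter long as well. For $w=0$ this agrees with (iii). The pairs $(s,x)$ with $s \in J$ and $x$ a long orbit of $K_s^w$ form a compact set $\mathcal L_w$. By the Arzel\`a--Ascoli theorem, $\mathcal L_w$ lies in any given neighborhood of $\mathcal L_0$ once $w$ is small. In particular $\chi(H-s)=1$ near every long orbit. By (\ref{eqn:sderivative}), $-\partial_sK_s^w>T$ along every long orbit.

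We now choose the functions $v_l$. Let $(s,x) \in \mathcal L_0$ and write $\phi^t := \phi^t_{K_s^0}$. The derivative of $\phi^1_{K_s^w}(x(0))$ with respect to $w_l$ at $w=0$ is
\[ \int_0^1 D\phi^{1-t}\big(X_{v_l(t,\cdot)}(x(t))\big)\,dt. \]
A suitable choice of $v_l$ makes this any prescribed tangent vector at $x(1)$. Since $\mathcal L_0$ is compact, we can choose finitely many $v_l$ so that $w \mapsto \phi^1_{K_s^w}(x(0))$ is a submersion at $w=0$ for all $(s,x) \in \mathcal L_0$. The same is then true at all small $w$ and all $(s,x) \in \mathcal L_w$. Thus the triples $(s,w,x)$, with $s$ interior to $J$, $w$ small and $(s,x) \in \mathcal L_w$, are cut out transversally and form a manifold. The regular values of its projection to $(s,w)$ are the parameters for which all long orbits are non-degenerate. By the theorems of Sard and Fubini there is a small $w$ such that $(s,w)$ is a regular value for almost every $s$. Fix this $w$ and put $K_s := K_s^w$.

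{\it Step 4: Conclusion.}
Let $J''$ be the set of interior points $s$ of $J$ at which all long orbits are non-degenerate. It has full measure, and it is open because $\mathcal L_w$ is compact. Near a point of $J''$ the long orbits form finitely many smooth families $Z_{N+1}(s),\dots,Z_P(s)$. Their actions satisfy $A_i'(s)>T$ by (\ref{eqn:variation}). Any orbit outside $Z_1(s),\dots,Z_P(s)$ has action equal to $\nu$ or less than $-2$. So (3) holds on $J''$. All the $A_i$ are strictly increasing, so the points $s \in J''$ with $-1 \in \Spec(K_s)$ form a closed discrete subset of $J''$. Removing them gives $J'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:speed}]
Let $\epsilon>0$. Because $\cH(M_{c_1})$ is directed, Lemma \ref{lemma:spectral} (1) gives a single $K^+ \in \cH(M_{c_1})$ with $\sigma_j(K^+) \leq \sigma_j(M_{c_1})+\epsilon$ for all $j \leq k$. Apply Lemma \ref{lemma:family} to $K^+$ and a small $\delta$. For $s \in J'$ we have $K_s \in \cH(M_{c_0})$ and $K_s \geq K^+$. Therefore
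\begin{equation} \label{eqn:sandwich}
r\ell_1 \leq \sigma_j(M_{c_0}) \leq \sigma_j(K_s) \leq \sigma_j(M_{c_1})+\epsilon \qquad (j \leq k).
\end{equation}
The function $S(s) := \sum_{j \leq k} \sigma_j(K_s)$ is non-decreasing on $J'$, since $\partial_sK_s \leq 0$. So it is differentiable at almost every point of $J'$. Let $s_0$ be such a point. We claim that
\begin{equation} \label{eqn:claim}
S'(s_0) \geq \tau_1+\cdots+\tau_k.
\end{equation}

Take the functions $A_1,\dots,A_P$ given by Lemma \ref{lemma:family} near $s_0$. Form a list in which $A_i$ appears $m_i$ times if $i \leq N$ and once if $i>N$. By (\ref{eqn:sandwich}), every orbit of $K_s$ with action near $\sigma_j(K_s)$ belongs to one of the sets $Z_i(s)$. So Lemma \ref{lemma:spectral} (3) shows that, for each $s$ near $s_0$, the number $S(s)$ is the sum of the values at $s$ of $k$ different entries of the list.

There are only finitely many ways to choose $k$ entries. Hence one choice, with sum $A$, satisfies $S(s_l)=A(s_l)$ along a sequence $s_l \to s_0$ with $s_l \neq s_0$. Both $S$ and $A$ are differentiable at $s_0$, so $S(s_0)=A(s_0)$ and $S'(s_0)=A'(s_0)$. The bounds on $A_i'$ in Lemma \ref{lemma:family} and the definition of the speed sequence now give (\ref{eqn:claim}).

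Extend $S$ to a non-decreasing function on $J$ with the same infimum and supremum. The integral of the derivative of a non-decreasing function is at most its total increase. So (\ref{eqn:sandwich}) and (\ref{eqn:claim}) imply
\[ (c_1-c_0-\delta)(\tau_1+\cdots+\tau_k) \leq \sum_{j=1}^k \big(\sigma_j(M_{c_1})-\sigma_j(M_{c_0})\big) + k\epsilon. \]
Let $\delta$ and $\epsilon$ tend to zero.
\end{proof}

\section{Short Trajectories near a Fixed Energy Level} \label{section:controlled}

We verify Definition \ref{defn:controlled} in the two situations that we need. For the open case, define
\[ \ev : (0,\infty) \times T_q^*Q \to Q \times \R, \qquad \ev(t,p) := \big(\pi(\phi_H^t(p)),H(p)\big). \]
Both sides have dimension $n+1$, and $\ev^{-1}(q',c)$ is the set of chords of energy $c$.

\begin{lemma} \label{lemma:chords}
Let $(q',c)$ be a regular value of $\ev$ with $q' \neq q$. Then $N_c(T)$ is finite for all $T$. If $T>0$ is not the time of a chord of energy $c$, then $H$ is $T$-controlled on $[c,c+\eta]$ for all small $\eta>0$, with all weights equal to $1$. The speed sequence satisfies $\tau_j \to \min(T_j(c),T)$ as $\eta \to 0$.
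\end{lemma}

\begin{proof}
Since $q \neq q'$ and $H$ is proper, the times of chords with energy in $[c,c+1]$ have a positive lower bound. So those with time at most a given number form a compact set. The chords of energy $c$ are isolated, and hence $N_c(T)$ is finite.

Choose $T'>T$ so that no chord of energy $c$ has time in $[T,T']$. By compactness and the inverse function theorem, the chords of time at most $T'$ and of energy $e \in [c,c+\eta]$ form finitely many smooth families $(t_i(e),p_i(e))$ of regular points of $\ev$, provided $\eta$ is small. This gives \ref{item:families}. It also gives the last assertion once we know that the weights can be taken to be $1$.

For this we show that the orbit in \ref{item:weights} is non-degenerate. That is, if $f'(e)=t_i(e)$ and $f''(e)>|t_i'(e)|$, then the map $p \mapsto \pi(\phi_H^{f'(H(p))}(p))$ on $T_q^*Q$ has injective derivative at $p_i(e)$. Let $\xi$ lie in the kernel. Then $(f''(e)\,dH(\xi),\xi)$ is killed by the derivative of the first component of $\ev$. As $\ev$ is a local diffeomorphism at $(t_i(e),p_i(e))$, the kernel of that derivative is the line spanned by $(t_i'(e),p_i'(e))$. Also $dH(p_i'(e))=1$. So $\xi=\kappa\, p_i'(e)$ and $\kappa f''(e) = \kappa\, t_i'(e)$ for some $\kappa \in \R$. This forces $\kappa=0$.
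\end{proof}

The next lemma concerns the closed case.

\begin{lemma} \label{lemma:periodic}
Let $c$ be a regular value of $H$ such that $\Sigma := H^{-1}(c)$ has finitely many geometrically distinct periodic orbits. Then there are a smooth function $u : T^*Q \to (0,\infty)$, equal to $1$ outside a compact set, and integers $d_0 \geq n$ and $b_0$ with the following property. Put $\widetilde H := u \cdot (H-c)$. For every degree $d>d_0$ there are arbitrarily large $T$ such that, for all small $\eta>0$, the function $\widetilde H$ is $T$-controlled on $[0,\eta]$ with weights whose sum is at most $b_0$.
\end{lemma}

\begin{proof}
Let $y$ be one of the simple periodic orbits in $\Sigma$. On a tubular neighborhood of $y$ in $T^*Q$ there is a closed $1$-form which is positive on $X_H$ along $y$. Adding a large multiple of it to $\lambda$ gives a local primitive $\lambda_y$ of $\omega$ with $\lambda_y(X_H)>0$ near $y$. The vector field $Y$ defined by $\iota_Y\omega=\lambda_y$ satisfies $dH(Y)=\lambda_y(X_H)>0$. Its flow therefore identifies a neighborhood of $y$ with $(1-\epsilon,1+\epsilon) \times U_y$, where $\{1\} \times U_y$ is a neighborhood of $y$ in $\Sigma$. In these coordinates $\lambda_y=\varrho\vartheta_y$ for the contact form $\vartheta_y := \lambda_y|_{U_y}$. Choose these neighborhoods to be disjoint for different $y$. Then $y$ is the only simple closed Reeb orbit of $\vartheta_y$. Let $t_y$ be its period.

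Near $y$ the quotient $(\varrho-1)/(H-c)$ is smooth and positive. Let $u$ be a positive smooth function which agrees with this quotient near each $y$ and equals $1$ outside a compact set. Then $\widetilde H$ is proper and bounded below, and $\Sigma=\widetilde H^{-1}(0)$ is a regular level. After shrinking the neighborhoods we have $\widetilde H=\varrho-1$ on each of them. There the flow of $\widetilde H$ is the Reeb flow of $\vartheta_y$ on every level.

Let $0<T<T'$ be such that $[T,T']$ contains no multiple of any $t_y$. There are such pairs with $T$ arbitrarily large. The periods of trajectories of $\widetilde H$ near $\Sigma$ have a positive lower bound. So by the Arzel\`a--Ascoli theorem, for small $\eta$ every trajectory with energy $e \in [0,\eta]$ and time at most $T'$ lies in one of the product neighborhoods. It projects to a closed Reeb orbit in $U_y$. Hence it is the $m$-fold cover of $\{1+e\} \times y$, for some $m$ with $mt_y<T$. This proves \ref{item:families}, with one family for each such pair $(y,m)$ and with times that do not depend on $e$.

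Take the constants $C_y$ in \ref{item:iteration} to be integers. Then \ref{item:weights} holds if $(y,m)$ is given weight $C_y$ when $|d-m\Delta_y| \leq C_y$ and weight $0$ otherwise. Let $d_0$ be the largest of $n$ and the numbers $C_y$. For $d>d_0$, only orbits with $\Delta_y>0$ have non-zero weights. So the sum of the weights is at most
\[ \sum_{y \,:\, \Delta_y>0} C_y \left( \frac{2C_y}{\Delta_y}+1 \right), \]
which is independent of $d$, $T$ and $\eta$.
\end{proof}

\section{Proof of the Main Theorem} \label{section:proof}

\subsection{The Inequality for Chords}

Fix $q$. By the theorems of Sard and Fubini, almost every $q' \neq q$ has the property that $(q',c)$ is a regular value of $\ev$ for almost every $c$. Fix such a point $q'$ and work in the open case.

Suppose first that (\ref{eqn:nested}) holds with $r>0$, and define spectral numbers using this $r$. By Lemma \ref{lemma:spectral} (2), the function
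\[ F(c) := \sigma_1(M_c)+\cdots+\sigma_k(M_c) \]
is non-decreasing on $[a,b]$, and $F(b)-F(a) \leq (R-r)(\ell_1+\cdots+\ell_k)$.

For almost every $c \in (a,b)$, the function $F$ is differentiable at $c$ and $(q',c)$ is a regular value of $\ev$. Fix such a $c$, and a number $T>0$ which is not the time of a chord of energy $c$. By Lemma \ref{lemma:chords} we may apply Theorem \ref{theorem:speed} on $[c,c+\eta]$. Dividing by $\eta$ and letting $\eta \to 0$ gives
\[ F'(c) \geq \sum_{j=1}^k \min(T_j(c),T). \]
Letting $T \to \infty$ gives $F'(c) \geq T_1(c)+\cdots+T_k(c)$. Since $\int_a^b F'(c)\,dc \leq F(b)-F(a)$, inequality (\ref{eqn:main}) follows.

Now let $r=0$. For each $a' \in (a,b)$ the set $M_{a'}$ contains $D_{r'}$ for some $r'>0$. So the integral over $[a',b]$ is at most $R(\ell_1+\cdots+\ell_k)$. Let $a'$ decrease to $a$. This proves part (a). \qed

\subsection{Infinitely Many Periodic Orbits}

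It is enough to fix $a>c_H$ and treat almost every $c>a$. Choose $r>0$ with $D_r \subset M_a$. For each degree $d>n$, write $\sigma_j^d$ for the spectral numbers of the closed case in degree $d$, where $1 \leq j \leq \dim \rH_d(\cP)$. The functions $c \mapsto \sigma_j^d(M_c)$ on $[a,\infty)$ are finite and non-decreasing, and there are countably many of them. So almost every $c>a$ is a regular value of $H$ at which all of them have a finite derivative. Fix such a value $c$.

Suppose that $H^{-1}(c)$ has only finitely many geometrically distinct periodic orbits. Let $u$, $\widetilde H$, $d_0$ and $b_0$ be as in Lemma \ref{lemma:periodic}, and put $\kappa := \max(1/u)$. Then
\[ \{\widetilde H \leq 0\}=M_c, \qquad \{\widetilde H \leq \eta\} \subset M_{c+\kappa\eta} \quad \text{for } \eta>0. \]
Put $k := b_0+1$. The Betti numbers of $\cP$ are unbounded, so there is a degree $d>d_0$ with $\dim \rH_d(\cP) \geq k$.

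Take $T$ and $\eta$ as in Lemma \ref{lemma:periodic}. The weights add up to less than $k$, so the speed sequence has $\tau_k=T$. Theorem \ref{theorem:speed} for $\widetilde H$ on $[0,\eta]$, together with Lemma \ref{lemma:spectral} (2), gives
\[ \sum_{j=1}^k \big(\sigma_j^d(M_{c+\kappa\eta})-\sigma_j^d(M_c)\big) \geq \eta T. \]
Dividing by $\eta$ and letting $\eta \to 0$, we get
\[ \kappa \sum_{j=1}^k \frac{d}{dc}\,\sigma_j^d(M_c) \geq T. \]
The left side is finite and does not depend on $T$, while $T$ can be arbitrarily large. This contradiction proves part (b). \qed

\begin{thebibliography}{AMMP}

\bibitem[AASS]{AASS} A.~Abbondandolo, M.~R.~R.~Alves, M.~Sa\u{g}lam and F.~Schlenk, \emph{Entropy collapse versus entropy rigidity for Reeb and Finsler flows}, Selecta Math. 29 (2023).

\bibitem[AMMP]{AMMP} A.~Abbondandolo, L.~Macarini, M.~Mazzucchelli and G.~P.~Paternain, \emph{Infinitely many periodic orbits of exact magnetic flows on surfaces for almost every subcritical energy level}, J. Eur. Math. Soc. 19 (2017).

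\bibitem[AS]{AS} A.~Abbondandolo and M.~Schwarz, \emph{On the Floer homology of cotangent bundles}, Comm. Pure Appl. Math. 59 (2006).

\bibitem[AbS]{AbS} M.~Abouzaid and P.~Seidel, \emph{An open string analogue of Viterbo functoriality}, Geom. Topol. 14 (2010).

\bibitem[ADMP]{ADMP} M.~R.~R.~Alves, L.~Dahinden, M.~Meiwes and A.~Pirnapasov, \emph{$C^0$-stability of topological entropy for Reeb flows in dimension 3}, preprint (2023).

\bibitem[AM1]{AM1} M.~R.~R.~Alves and M.~Meiwes, \emph{Dynamically exotic contact spheres in dimensions $\geq 7$}, Comment. Math. Helv. 94 (2019).

\bibitem[AM2]{AM2} M.~R.~R.~Alves and M.~Meiwes, \emph{Braid stability and the Hofer metric}, Ann. H. Lebesgue 7 (2024).

\bibitem[BK]{BK} G.~Benedetti and J.~Kang, \emph{Relative Hofer--Zehnder capacity and positive symplectic homology}, J. Fixed Point Theory Appl. 24 (2022).

\bibitem[BPS]{BPS} P.~Biran, L.~Polterovich and D.~Salamon, \emph{Propagation in Hamiltonian dynamics and relative symplectic homology}, Duke Math. J. 119 (2003).

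\bibitem[CHO]{CHO} K.~Cieliebak, N.~Hingston and A.~Oancea, \emph{Loop coproduct in Morse and Floer homology}, J. Fixed Point Theory Appl. 25 (2023).

\bibitem[CMP]{CMP} G.~Contreras, J.~A.~G.~Miranda and L.~G.~Perona, \emph{Positive topological entropy of Tonelli Lagrangian flows}, arXiv:2402.11416.

\bibitem[Dah]{Dah} L.~Dahinden, \emph{Positive topological entropy of positive contactomorphisms}, J. Symplectic Geom. 18 (2020), arXiv:1807.00162.

\bibitem[Din]{Din} E.~I.~Dinaburg, \emph{On the relations among various entropy characteristics of dynamical systems}, Math. USSR Izv. 5 (1971).

\bibitem[EP]{EP} M.~Entov and L.~Polterovich, \emph{Lagrangian tetragons and instabilities in Hamiltonian dynamics}, Nonlinearity 30 (2017).

\bibitem[FHT]{FHT} Y.~F\'elix, S.~Halperin and J.-C.~Thomas, \emph{Rational homotopy theory}, Graduate Texts in Mathematics 205, Springer, 2001.

\bibitem[FS]{FS} U.~Frauenfelder and F.~Schlenk, \emph{Fiberwise volume growth via Lagrangian intersections}, J. Symplectic Geom. 4 (2006).

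\bibitem[GG]{GG} V.~L.~Ginzburg and B.~Z.~G\"urel, \emph{Local Floer homology and the action gap}, J. Symplectic Geom. 8 (2010).

\bibitem[Giv]{Giv} A.~B.~Givental, \emph{Lagrangian imbeddings of surfaces and unfolded Whitney umbrella}, Funct. Anal. Appl. 20 (1986).

\bibitem[GM]{GM} D.~Gromoll and W.~Meyer, \emph{Periodic geodesics on compact Riemannian manifolds}, J. Differential Geom. 3 (1969).

\bibitem[Gro]{Gro} M.~Gromov, \emph{Homotopical effects of dilatation}, J. Differential Geom. 13 (1978).

\bibitem[HV]{HV} H.~Hofer and C.~Viterbo, \emph{The Weinstein conjecture in cotangent bundles and related results}, Ann. Scuola Norm. Sup. Pisa 15 (1988).

\bibitem[HZ]{HZ} H.~Hofer and E.~Zehnder, \emph{Periodic solutions on hypersurfaces and a result by C.~Viterbo}, Invent. Math. 90 (1987).

\bibitem[HM]{HM} U.~Hryniewicz and L.~Macarini, \emph{Local contact homology and applications}, J. Topol. Anal. 7 (2015).

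\bibitem[LR]{LR} S.~Lisi and A.~Rieser, \emph{Coisotropic Hofer--Zehnder capacities and non-squeezing for relative embeddings}, J. Symplectic Geom. 18 (2020).

\bibitem[MS]{MS} L.~Macarini and F.~Schlenk, \emph{Positive topological entropy of Reeb flows on spherizations}, Math. Proc. Cambridge Philos. Soc. 151 (2011), arXiv:1008.4566.

\bibitem[Man]{Man} A.~Manning, \emph{Topological entropy for geodesic flows}, Ann. of Math. 110 (1979).

\bibitem[McL1]{McL12} M.~McLean, \emph{Local Floer homology and infinitely many simple Reeb orbits}, Algebr. Geom. Topol. 12 (2012).

\bibitem[McL2]{McL} M.~McLean, \emph{Affine varieties, singularities and the growth rate of wrapped Floer cohomology}, J. Topol. Anal. 10 (2018).

\bibitem[Pat]{Pat} G.~P.~Paternain, \emph{Geodesic flows}, Progress in Mathematics 180, Birkh\"auser, 1999.

\bibitem[Pra]{Pra} R.~Prasad, \emph{High-dimensional families of holomorphic curves and three-dimensional energy surfaces}, preprint (2024).

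\bibitem[Ser]{Ser} J.-P.~Serre, \emph{Homologie singuli\`ere des espaces fibr\'es}, Ann. of Math. 54 (1951).

\bibitem[Str]{Str} M.~Struwe, \emph{Existence of periodic solutions of Hamiltonian systems on almost every energy surface}, Bol. Soc. Brasil. Mat. 20 (1990).

\bibitem[VS]{VS} M.~Vigu\'e-Poirrier and D.~Sullivan, \emph{The homology theory of the closed geodesic problem}, J. Differential Geom. 11 (1976).

\bibitem[Vit]{Vit} C.~Viterbo, \emph{Functors and computations in Floer homology with applications, I}, Geom. Funct. Anal. 9 (1999).

\bibitem[Web]{Web} J.~Weber, \emph{Noncontractible periodic orbits in cotangent bundles and Floer homology}, Duke Math. J. 133 (2006).

\bibitem[Yom]{Yom} Y.~Yomdin, \emph{Volume growth and entropy}, Israel J. Math. 57 (1987).

\bibitem[Zil]{Zil} W.~Ziller, \emph{Geometry of the Katok examples}, Ergodic Theory Dynam. Systems 3 (1983).

\end{thebibliography}

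\end{document}
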